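\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}\def\D{{\mathbb D}}
\def\RE{\R^{\mathrm{RE}}}\def\REe{\R^{\mathrm{RE}}_{\exp}}
\def\alg{\mathrm{alg}}\def\trans{\mathrm{trans}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Reg}{Reg}

\begin{document}

\title{A degree-free form of Wilkie's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be definable using the real exponential and the restricted sine.
We count the algebraic points of height at most $H$, of any degree, that
have a proportion at least $\rho$ of their conjugates in the
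transcendental part of $A$. Their number is bounded by a polynomial in
$1/\rho$ and $\log H$. Taking $1/\rho$ to be the degree recovers Wilkie's
conjecture and Pila's refinements of it. It follows that a Galois orbit
of size $d$ and bounded height has $O(d^{1-\delta})$ points in the
transcendental part. For restricted elementary functions we also treat
complex analytic sets, and $\delta$ depends only on the ambient dimension.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the main results}

We work with the structures
\[
 \RE=(\R,<,+,\cdot,\exp|_{[0,1]},\sin|_{[0,\pi]}),\qquad \REe=(\RE,\exp),
\]
allowing real parameters. Put $I=(-2,2)$. A \emph{presentation} of
$A\subset\R^n$ of format $F$ and degree $D$ expresses $A$ as a union of at
most $D$ sets of the following kind. Each is the projection to the first
$n$ coordinates of a set of points $(v,u,z)\in\R^a\times I^c\times\R^b$,
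with $a+b+c\le F$, defined by at most $D$ equations and strict
inequalities between real polynomials of degree at most $D$ in
\begin{equation}\label{eq:ring}
 v_i,\qquad u_i,\ e^{u_i},\ \cos u_i,\ \sin u_i,\qquad z_i,\ e^{z_i}.
\end{equation}
The presentation is \emph{restricted} if $b=0$. By model completeness,
every $\REe$-definable set has a presentation \cite{vdDM,BCN}, and every
$\RE$-definable set has a restricted one \cite{vdD}.

As usual, $A^\alg$ is the union of the connected semialgebraic subsets of
$A$ having positive dimension, and $A^\trans=A\setminus A^\alg$. For
subsets of $\C^n$ these notions refer to $\R^{2n}$. For
$x\in\bar\Q^n\subset\C^n$, let $H(x)$ be the largest absolute
multiplicative height of a coordinate, and let $\mathcal O(x)$ be the
orbit of $x$ under $\operatorname{Gal}(\bar\Q/\Q)$. For $B\subset\C^n$ set
\[
 B[\rho,H]:=\{x\in B\cap\bar\Q^n:\ H(x)\le H,\quad
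 \#(\mathcal O(x)\cap B)\ge\rho\cdot\#\mathcal O(x)\}.
\]
Throughout, $0<\rho\le1$ and $H\ge3$. The degree of $x$ is not bounded in
this definition, so even the finiteness of $A^\trans[\rho,H]$ needs proof.

\begin{Thm}\label{thm:main}
Let $A\subset\R^n$ be $\REe$-definable, with a presentation of format $F$
and degree $D$. There are $N=N(F)$ and $\kappa=\kappa(F)$ such that
\[
 \#A^\trans[\rho,H]\le N\cdot(D\rho^{-1}\log H)^\kappa .
\]
\end{Thm}

A point of $A^\trans$ of degree at most $g$ and height at most $H$ belongs
to $A^\trans[1/g,H]$, because it is one of its own conjugates. Thus
Theorem~\ref{thm:main} contains both main theorems of Binyamini and
Novikov \cite{BN}, as well as the later bounds polynomial in $g$ and
$\log H$ for $\R_{\exp}$ and $\REe$ \cite{BNZ,BCN}.

In the restricted structure we can take non-real conjugates into account,
and make the exponent independent of the set.

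\begin{Thm}\label{thm:restricted}
Let $A$ be either a subset of $\R^n$ or a locally closed complex analytic
subset of $\C^n$. Suppose $A$ has a restricted presentation of format $F$
and degree $D$. There is $N=N(F,D)$ such that
\[
 \#A^\trans[\rho,H]\le N\cdot(\rho^{-1}\log H)^\kappa,\qquad
 \kappa=(2n+1)^n .
\]
\end{Thm}

Both theorems have the following consequence.

\begin{Cor}\label{cor:orbits}
Let $A,N,\kappa$ be as in either theorem, and put $\delta=1/(\kappa+1)$.
If $S\subset\bar\Q^n$ is a finite Galois-stable set of points of height at
most $H$, then
\[
 \#(S\cap A^\trans)\le(N+1)\cdot(D\cdot\#S\cdot\log H)^{1-\delta}.
\]
\end{Cor}

In particular, a point of degree $d$ and bounded height has
$O(d^{1-\delta})$ conjugates in $A^\trans$. If a fixed proportion of its
conjugates lie in $A^\trans$, its logarithmic height must grow like a power
of $d$. A power saving is the correct form of the estimate: for sets of
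dimension $m$ the corollary fails with any $\delta>2/(m+2)$
(Proposition~\ref{prop:sharp}).

\subsection{Background}

Extending the work of Bombieri and Pila \cite{BP}, Pila and Wilkie
\cite{PW} showed that the transcendental part of a set definable in an
o-minimal structure has $O(H^\varepsilon)$ rational points of height at
most $H$. Wilkie conjectured that a power of $\log H$ suffices in
$\R_{\exp}$. Pila \cite{Pila} formulated versions for a fixed number field
and for points of fixed degree.

Binyamini and Novikov \cite{BN} proved all three statements for $\RE$.
Binyamini, Novikov and Zak \cite{BNZ} obtained a bound polynomial in the
degree $g$ and in $\log H$, for restricted Pfaffian functions and for
$\R_{\exp}$. The result closest to ours is due to Binyamini, Carmon and
Novikov \cite[Theorem~B]{BCN}. It gives such a bound for $\REe$, polynomial
also in the degree of the set.

These bounds do not control how much of a single orbit can lie on the set,
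since for that purpose the exponent of $g$ would have to be less than one.
There is also an obstacle in the proofs. In \cite{BNZ,BCN} the set is cut
into pieces and a separate hypersurface is found for each piece. The
number of pieces grows polynomially with the degree of the hypersurfaces.
An orbit may be spread evenly over the pieces, which lowers $\rho$, which
raises the required degree and hence the number of pieces again.

\subsection{Overview of the proof}

\subsubsection{Small polynomials}
We construct one integer polynomial that is very small on the whole of a
given set with empty interior (Theorem~\ref{thm:small}). Every conjugate
lying on the set then contributes to the product formula, and the degree
of the point cancels. The polynomial comes from the box principle, as in
Wilkie's approach to algebraic points \cite{Wnotes}, which is also used in
\cite{BNZ}. On a complex analytic set the number of conditions to be
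imposed is controlled by the volume. This suffices for $\RE$.

\subsubsection{Unrestricted exponentials}
Here the quantified variables $z$ may be arbitrarily large, and no volume
bound is available. We show that a point of the set satisfies one of two
conditions. Either it is extremely close to an $\RE$-definable set with
empty interior, \emph{whose degree does not depend on the precision}, or
an integer linear form in $z$ lies in one of a few short intervals. In the
first case the restricted construction applies. In the second, one
exponential can be replaced by a restricted one. This is a quantitative
relative of the valuation inequality in Wilkie's proof of model
completeness \cite{W96}.

\subsubsection{Counting}
We finish by induction on the dimension of an algebraic variety containing
the points, following \cite[\S6]{BN}. All varieties are defined over $\Q$,
so orbits are never broken up.

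\subsection{Contents of this paper}

Small polynomials are introduced in \S\ref{sec:small}, and the Pfaffian
estimates are collected in \S\ref{sec:pfaff}. In \S\ref{sec:log} we study
$\RE$-definable functions on a logarithmic scale, and in \S\ref{sec:exp} we
eliminate the unrestricted exponentials. The main results are proved in
\S\ref{sec:count}. The lower bound and the remaining questions appear in
\S\ref{sec:concluding}.

\section{Small polynomials on analytic sets}\label{sec:small}

We write $\D(r)$ for the closed polydisc of radius $r$ about the origin.
Distances are in the maximum norm unless stated otherwise.

\subsection{Small sets and the product formula}

\begin{Def}\label{def:small}
Let $d\ge1$ be an integer and $\Lambda\ge1$. A set
$X\subset\D(1)\subset\C^k$ is \emph{$(d,\Lambda)$-small} if there is a
nonzero $P\in\Z[x_1,\dots,x_k]$ of degree at most $d$, with the absolute
values of its coefficients summing to at most $e^d$, such that
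$|P|\le e^{-\Lambda d}$ on $X$.
\end{Def}

\begin{Lem}\label{lem:rules}\leavevmode
\begin{enumerate}
\item If $X_i$ is $(d_i,2\Lambda+1)$-small for $i=1,2$, then $X_1\cup X_2$
is $(2d_1d_2,\Lambda)$-small.
\item If $X$ is $(d,\Lambda+1)$-small, then the set of points of $\D(1)$
within distance $e^{-(\Lambda+3)d}$ of $X$ is $(d,\Lambda)$-small.
\end{enumerate}
\end{Lem}
\begin{proof}
For (1) take $P_1^{d_2}P_2^{d_1}$. For (2), the Lipschitz constant of $P$
on $\D(1)$ is at most $de^d\le e^{2d}$.
\end{proof}

\begin{Lem}\label{lem:vanish}
Let $X,P$ be as in Definition~\ref{def:small}, and let $f:\C^n\to\C^k$ be
a coordinate projection. Suppose that $H(x)\le H$ and that a proportion at
least $\rho$ of $\mathcal O(x)$ lies in $f^{-1}(X)$. If
$\Lambda>(1+k\log H)/\rho$, then $P(f(x))=0$.
\end{Lem}
\begin{proof}
Let $y=P(f(x))$. At each place $v$ of $\Q(x)$ we have
$|y|_v\le c_v\prod_i\max(1,|f_i(x)|_v)^d$, where $c_v=e^d$ for
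archimedean $v$ and $c_v=1$ otherwise. For a proportion at least $\rho$ of
the complex embeddings $\sigma$ we have $|\sigma y|\le e^{-\Lambda d}$. If
$y\ne0$, the product formula divided by $[\Q(x):\Q]$ gives
$0\le-\rho\Lambda d+d+kd\log H$, a contradiction.
\end{proof}

\subsection{Construction from a volume bound}

The next proof uses Monge--Amp\`ere mass to bound the number of
interpolation conditions. This idea is familiar from the theory of
Kolmogorov widths, see \cite{Nivoche}.

\begin{Prop}\label{prop:analytic}
Let $Z=Z_0\cup\dots\cup Z_{k-1}\subset\C^N$, where $Z_j$ is analytic of
pure dimension $j$. Let $\nu\ge1$ bound the sum of the volumes of the sets
$Z_j\cap\D(4)$, and let $f:\C^N\to\C^k$ be linear. There is $C=C(N,f)$ such
that $X=f(Z\cap\D(3))\cap\D(1)$ is $(d,\Lambda)$-small whenever
$d\ge C\nu\Lambda^k$.
\end{Prop}
\begin{proof}
Put $V=(\Lambda+3)d$. Let $\mathcal P$ be the space of complex polynomials
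of degree at most $d$ on $\C^k$, with the Euclidean norm $|\cdot|_2$ on
coefficients. Its dimension satisfies $R\asymp d^k$, and we may assume
$R\le e^{d/2}$. By John's theorem there is a Hermitian seminorm $q$ with
$q(P)\le\sup_X|P|\le Rq(P)$. Diagonalizing $q$, write
$\mathcal P=E\oplus E'$ orthogonally, with $q\ge e^{-V}|\cdot|_2$ on $E$
and $q\le e^{-V}|\cdot|_2$ on $E'$. We claim that
\begin{equation}\label{eq:rank}
 r:=\dim E=O(\nu V^{k-1}).
\end{equation}

Choose $p_1,\dots,p_r\in Z\cap\D(3)\cap f^{-1}(X)$ maximizing the absolute
value of the determinant of a basis of $E$ at the points $f(p_i)$.
Cramer's rule gives $P_i\in E$ with $P_i(f(p_j))=\delta_{ij}$ and
$\sup_X|P_i|\le1$. Hence $|P_i|_2\le e^V$. Consider the map
\[
 g(u)=\sum_{i=1}^rP_i(f(u))^2\,(u-p_i).
\]
It is bounded by $e^{O(V)}$ on $\D(5)$. At each $p_i$ it vanishes and its
derivative is the identity. So for $\tau=e^{-C_1V}$, with $C_1$ a large
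constant, we have in the Euclidean norm
\[
 \tfrac12\|u-p_i\|\le\|g(u)\|\le2\|u-p_i\|
 \qquad\text{for }\|u-p_i\|\le2\tau .
\]
In particular the balls $B_i$ of radius $\tau$ about the $p_i$ are
disjoint.

The function $\psi=\log\max(\|g\|,\tau/4)$ is plurisubharmonic, and
$|\psi|=O(V)$ on $\D(4)$. Suppose $p_i\in Z_j$. The set
$\{\|g\|\le\tau/4\}\cap B_i$ is compact, so the mass of
$(dd^c\psi)^j\wedge[Z_j]$ in $B_i$ is at least the generalized Lelong
number of $[Z_j]$ at $p_i$ for the weight $\log\|g\|$. By the comparison
theorem this is the multiplicity of $Z_j$ at $p_i$, which is at least one
\cite[III.5, III.7]{Dem}. On the other hand, the Chern--Levine--Nirenberg
inequality \cite[III.3]{Dem} bounds the total mass in $\D(7/2)$ by
$O(\nu V^j)$. Summing over $j$ proves \eqref{eq:rank}.

There are at least $e^{Rd/2}$ polynomials in $\mathcal P$ with integer
coefficients in $[0,e^{d/2}]$. Their projections to $E$ can be covered by
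$e^{O(rV)}$ sets of diameter $e^{-V}$. Since $rV=O(\nu\Lambda^kd^k)$, two
of the projections lie in the same set if $C$ is large. The difference $P$
of these two polynomials has coefficients of total size at most $e^d$, and
\[
 \sup_X|P|\le\sqrt R\,e^{-V}+Re^{-V}e^d\le e^{-\Lambda d}.\qedhere
\]
\end{proof}

\section{The Pfaffian estimates}\label{sec:pfaff}

From now on, all formats and numbers of variables are bounded in terms of
the initial format $F$. We write $\poly(\cdots)$ for a quantity bounded by
a polynomial in the arguments, the polynomial depending only on $F$.

\subsection{Strata}

For a tuple of functions $G$, let $\Reg G$ be the set of common zeros at
which their differentials are independent. A \emph{stratum} is a set
defined by equations and strict inequalities in the ring generated by
\eqref{eq:ring}, which is an open subset of $\Reg G$ for some of its
equations $G$.

This ring consists of Pfaffian functions and is closed under
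differentiation. By Gabrielov and Vorobjov \cite{GV}, a set defined by $D$
conditions of degree $D$ is therefore a union of $\poly(D)$ strata, each
defined by $\poly(D)$ conditions of degree $\poly(D)$.

\begin{Lem}\label{lem:strata}
A set with a presentation of degree $D$ has a presentation of degree
$\poly(D)$ by strata on which the projection is an immersion. The number
$b$ does not increase.
\end{Lem}
\begin{proof}
Stratify, and argue by induction on the dimension of a stratum $Y$.
Stratifying again according to the vanishing of minors, we may assume that
the projection has constant rank $r$ on $Y$. Suppose $r<\dim Y$. Add a
variable equal to the reciprocal of the product of the functions required
to be positive on $Y$, including the $4-u_i^2$. This makes $Y$ closed in
its ambient space $\R^M$.

The pairs $(y,a)\in Y\times\R^M$ for which $y-a$ is normal to the fiber
through $y$ form a set of dimension $M+r$. So for generic $a$ the
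corresponding points $y$ form a set of dimension at most $r$. This set is
defined by the vanishing of minors. It meets every fiber, at a point
nearest to $a$. Replace $Y$ by it and continue.
\end{proof}

\subsection{Volumes}

An \emph{elementary polynomial} on $\C^N$ is a polynomial in the functions
$u_i,e^{u_i},\cos u_i,\sin u_i$.

\begin{Lem}\label{lem:volume}
Let $x_1,\dots,x_n$ be linear forms on $\C^N$. Let $Z\subset\C^N$ be
defined by elementary polynomials of degree at most $D$, together with
polynomials in $x_1,\dots,x_n$ of degree at most $d$, where $d\ge1$. For
each $j$, the union of the $j$-dimensional components of $Z$ has volume at
most $\poly(D)\,d^{2n}$ in $\D(4)$.
\end{Lem}
\begin{proof}
By Wirtinger's formula it suffices to bound the number of isolated
solutions in $\D(4)$ after $j$ coordinates are fixed. These remain isolated
solutions of a square system formed from generic linear combinations of
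the equations. Subtracting small generic constants produces at least as
many nondegenerate solutions in the interior of $\D(5)$.

Introduce the $x_i$ as new variables and separate real and imaginary
parts. We obtain a square system of polynomials in a fixed Pfaffian chain.
It has degree at most $d$ in the $2n$ variables
$\operatorname{Re}x_i,\operatorname{Im}x_i$. It has degree $O(D)$ in the
other variables and in the members of the chain, and the chain does not
involve the $x_i$.

Now apply Khovanskii's elimination \cite{Kh}, keeping track of the two
degrees separately. Each step replaces the last member of the chain by a
new variable. It bounds the number of nondegenerate solutions by the
numbers for two new systems, each having one extra equation. The extra
equation prescribes the value either of a Jacobian determinant or of a
proper rational function of bounded degree. So each step multiplies both
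degrees by at most a constant. We end with $O(1)$ polynomial systems of
bidegree $(O(d),O(D))$, and the bihomogeneous B\'ezout theorem gives the
bound.
\end{proof}

\subsection{Sharp o-minimality}

To use arbitrary formulas in $\RE$ we need the results of Binyamini and
Vorobjov \cite{BV}, applied to the elementary polynomials. See
\cite[\S\S2--3]{BNZ} for a summary.

\begin{Fact}\label{fact:sharp}
The $\RE$-definable sets can be assigned formats and degrees with the
following properties.
\begin{enumerate}
\item A set with a restricted presentation of degree $D$ has bounded
format and degree $\poly(D)$. Finite unions preserve the format and add the
degrees.
\item A formula of bounded length, applied to sets of degree $D$ and with
arbitrary real parameters, defines a set of bounded format and degree
$\poly(D)$.
\item Any $\poly(D)$ sets of degree $D$ admit a compatible cell
decomposition into $\poly(D)$ cells of bounded format and degree
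$\poly(D)$. Definable choice holds with the same bounds.
\item A set $X\subset[-1,1]^k$ of degree $D$ is covered by the projections
of $\poly(D)$ sets $\Reg G\cap I^N$ of dimension at most $\dim X$. Here $N$
is bounded, and $G$ consists of real elementary polynomials of degree
$\poly(D)$.
\end{enumerate}
\end{Fact}

\begin{Cor}\label{cor:RE-small}
An $\RE$-definable set $X\subset[-1,1]^k$ of degree $D$ with empty interior
is $(d,\Lambda)$-small for every $d$ beyond a bound of the form
$\poly(D)\Lambda^k$.
\end{Cor}
\begin{proof}
Each set $\Reg G$ in Fact~\ref{fact:sharp}(4) lies in the components of
dimension less than $k$ of the complex zero set of $G$. Apply
Lemma~\ref{lem:volume} and Proposition~\ref{prop:analytic} to the union of
all these components.
\end{proof}

\section{Definable functions on a logarithmic scale}\label{sec:log}

In this section definable means $\RE$-definable, and $\R_+=(0,\infty)$. The
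three lemmas below are closely related to the polynomially effective
preparation theorems of \cite{Carmon,BCN}. We prove the forms we need
directly. The use of annuli follows the monomialization lemma of
\cite{BNcells}.

\subsection{One variable}

We use the following distortion theorem \cite[Theorem~5.1]{Hay}. If $h$ is
holomorphic and nonvanishing on a disc of radius $r$, and takes each value
at most $p$ times, then
\begin{equation}\label{eq:hayman}
 |h'/h|\le4p/r\quad\text{at the center of the disc.}
\end{equation}

\begin{Lem}\label{lem:one}
Let $f:\R_+\to\R_+$ be definable of degree $D$, and put
$\varphi(s)=\log f(e^s)$. There are $K=\poly(D)$ and a nonempty set
$\Sigma\subset\R$ of at most $K$ points with the following property. On
each component $J$ of $\{s:\dist(s,\Sigma)>1\}$, the function $\varphi$ is
differentiable and
\begin{equation}\label{eq:slope}
 |\varphi'(s)-q_J|\le Ke^{-\dist(s,\Sigma)/K},
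\end{equation}
where $q_J$ is a rational number of height at most $K$.
\end{Lem}
\begin{proof}
Adding points to $\Sigma$ preserves \eqref{eq:slope}, so we may work on
$\poly(D)$ intervals separately. Replacing the variable $t$ or the function
$f$ by its reciprocal, we need only treat the part of the graph in
$(0,1]^2$. Cover it using Fact~\ref{fact:sharp}(4). Finite pieces only
contribute points to $\Sigma$. So consider a piece $\Reg G$ of dimension
one. Let $C\subset\C^N$ be the closure of the complex regular zero set of
$G$. It is an analytic curve, and we regard $t,f$ as its first two
coordinates.

By \cite[\S5.3]{BN}, each point of $I^N$ is the center of a Weierstrass
polydisc $\Delta=\Delta_z\times\Delta_w$ for $C$. This is a polydisc in
unitary coordinates, with $\Delta_z$ a disc, such that
$C\cap\Delta\to\Delta_z$ is a finite branched covering. It can be chosen
inside the unit ball about the point, with radii at least $1/\poly(D)$ and
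with covering degree $\poly(D)$. So $I^N$ is covered by $\poly(D)$ such
polydiscs, each shrunk by a factor of two. Fix one of them.

The set $C\cap\Delta$ is definable of degree $\poly(D)$. Hence each level
set of $t$ or $f$ on it has at most $p=\poly(D)$ isolated points. Let
$B\subset C\cap\Delta$ consist of the singular points, the ramification
points over $\Delta_z$, and the isolated zeros and isolated critical points
of $t$ and $f$. Then $\#B=\poly(D)$.

Choose a concentric circle in $\Delta_z$, of relative radius between $1/2$
and $3/4$, at distance at least $1/\poly(D)$ from the image of $B$. Let
$C'$ be the part of $C\cap\Delta$ over the closed disc that it bounds. On
each sheet near the circle, $t$ is constant or satisfies
\eqref{eq:hayman}. So the finite values of $\log|t|$ on $\partial C'\cup B$
lie in $\poly(D)$ intervals of length $\poly(D)$. Choose $\Sigma$ so that
all these values are within distance one of it.

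Over each annulus $\{\log|t|\in J\}$, the map $t:C'\to\C$ is now a finite
unramified covering. A component of this covering is an annulus with a
coordinate $\zeta$ such that $\zeta^\mu=t$, where $\mu\le p$. We may
disregard components on which $f\equiv0$. On the others $f$ has no zeros,
and \eqref{eq:hayman} applied in the coordinate $\log\zeta$ gives
$|\zeta f'/f|\le4p$ at logarithmic distance at least one from the boundary.
The constant Laurent coefficient of $\zeta f'/f$ is a winding number $l$,
so $l\in\Z$ and $|l|\le4p$. Cauchy's estimates for the other coefficients
give
\[
 |\zeta f'/f-l|=O(pe^{-r})
\]
at logarithmic distance $r\ge2$ from the boundary.

Finally, decompose into cells the set of real points of $C'$ lying over the
graph of the given function. Add to $\Sigma$ the logarithms of the positive
endpoints of their $t$-projections. Over each remaining interval, a cell is
an arc in a single annulus. This gives \eqref{eq:slope} with $q_J=l/\mu$,
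once we also add to $\Sigma$ its translates by integers of size at most
$2p+1$.
\end{proof}

\subsection{Values of a function}

The degree of $X_\beta$ in the next lemma is bounded independently of $M$.
This is the point on which \S\ref{sec:exp} depends.

\begin{Lem}\label{lem:values}
Let $\beta:[-1,1]^k\to\R_+$ be definable of degree $D$. There are
$K=\poly(D)$ and a set $\Sigma_\beta\subset\R$ of at most $K$ points with
the following property. For each $M\ge1$ there is a definable set
$X_\beta\subset[-1,1]^k$, with empty interior and of degree at most $K$,
such that every $x\in[-1,1]^k$ satisfies
\[
 \dist(x,X_\beta)\le e^{-M}\qquad\text{or}\qquad
 \dist(\log\beta(x),\Sigma_\beta)\le KM .
\]
\end{Lem}
\begin{proof}
Write $L_s=\beta^{-1}(e^s)$. Let $\Sigma_\beta$ contain the endpoints of
the components of $\{s:L_s\ne\emptyset\}$. For $s$ in this set at distance
more than one from the endpoints, put
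\[
 \eta(s)=\sup\{\dist(x,L_{s'}):x\in L_s,\ |s'-s|\le1\}.
\]
Whenever $L_s\ne\emptyset$ choose $\xi(s)\in L_s$, definably in $e^s$, such
that $\sup_{|s'-s|\le1}\dist(\xi(s),L_{s'})\ge\eta(s)/2$ wherever $\eta$ is
defined. Since $\xi(s')\in L_{s'}$, we have
\begin{equation}\label{eq:eta}
 \eta(s)\le2\sup_{|s'-s|\le1}|\xi(s)-\xi(s')|.
\end{equation}

Apply Lemma~\ref{lem:one} to the functions $2+\xi_i$ of $e^s$, extended by
the value $2$, and add the resulting points to $\Sigma_\beta$. These
functions take values in $[1,3]$. So an interval $J$ with $q_J\ne0$ has
length $\poly(D)$, and we remove all such intervals by adding more points.
Now \eqref{eq:slope} and \eqref{eq:eta} give
\[
 \eta(s)\le K_1e^{-\dist(s,\Sigma_\beta)/K_1}
 \qquad\text{when }\dist(s,\Sigma_\beta)>2,
\]
with $K_1=\poly(D)$.

Let $s,s_0$ lie in the same component of
$\{\dist(\cdot,\Sigma_\beta)>KM\}$, with $L_s\neq\emptyset$. Pass from $s$
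to $s_0$ in steps of length one, the last possibly shorter. Summing
geometric series, we find that each point of $L_s$ is within
$O(K_1^2e^{-KM/K_1})$ of $L_{s_0}$. This is at most $e^{-M}$ for a suitable
$K=\poly(D)$.

Only finitely many level sets have interior. In each component choose $s_0$
so that $L_{s_0}$ has none, and let $X_\beta$ be the union of these level
sets. Each has degree $\poly(D)$, whatever the value of $s_0$.
\end{proof}

\subsection{Monomial relations}

\begin{Lem}\label{lem:monomial}
Let $V\subset\R^k\times\R_+^b$ be definable of degree $D$, with $b\ge1$.
Suppose that every fiber $V_x\subset\R_+^b$ has empty interior. Then $V$ is
covered by $\poly(D)$ sets of the form
\[
 \{(x,w):|\ell\cdot\log w-\log\beta(x)|\le\poly(D)\},
\]
where $\ell\in\Z^b\setminus\{0\}$, $|\ell|=\poly(D)$, and
$\beta:\R^k\to\R_+$ is definable of degree $\poly(D)$.
\end{Lem}
\begin{proof}
We use induction on $b$, and may assume that $V$ is a cell. If $b=1$, it is
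the graph of a function $\beta$. Let $b\ge2$. If $V$ is a band over its
base, the inductive hypothesis applies to the base. Otherwise $V$ lies in a
graph $w_b=f(\theta,t)$, where $\theta=(x,w_1,\dots,w_{b-2})$ and
$t=w_{b-1}$. Extend $f$ by the value $1$.

Fix $\theta$ and apply Lemma~\ref{lem:one} to
$\varphi(s)=\log f(\theta,e^s)$. The bound $K$ can be taken independent of
$\theta$. Integrating \eqref{eq:slope}, we obtain $\poly(D)$ intervals $J$,
with complement of total length $\poly(D)$, on each of which
$\varphi(s)-q_Js$ varies by at most $1/2$.

To make this uniform in $\theta$, let $E_q$, for each rational $q$ of
height at most $K$, be the set of pairs $(\theta,e^s)$ such that
\[
 |\varphi(s')-\varphi(s)-q(s'-s)|\le1\qquad\text{whenever }|s'-s|\le2K^2 .
\]
Written multiplicatively, this condition is definable of degree $\poly(D)$.
Distinct rationals of height at most $K$ differ by at least $K^{-2}$. So if
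$[s-2K^2,s+2K^2]\subset J$, then $(\theta,e^s)\in E_q$ exactly when
$q=q_J$. For fixed $\theta$ this has two consequences.
\begin{itemize}
\item The values of $s$ belonging to no $E_q$ have total length $\poly(D)$.
\item On an interval contained in $E_q$, the function $\varphi(s)-qs$
varies by $\poly(D)$. Indeed, outside the intervals $J$ with $q_J=q$ there
remain $\poly(D)$ intervals of total length $\poly(D)$. On these the
function changes by at most one in each unit step.
\end{itemize}

Take a cell decomposition compatible with all the $E_q$, and choose a point
$t(\theta)$ definably in each fiber of each cell. We find that $V$ is
covered by $\poly(D)$ sets on which
\[
 |\log\mu-\log\gamma(\theta)|\le\poly(D).
\]
For a cell inside $E_q$ with $q=q_1/q_2$, we take $\mu=w_b^{q_2}t^{-q_1}$.
For a cell outside all the $E_q$, we take $\mu=t$. In both cases
$\gamma(\theta)$ is the value of $\mu$ on the graph of $f$ at $t(\theta)$.

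Apply the inductive hypothesis to the graph of $\gamma$, a subset of
$\R^k\times\R_+^{b-1}$, and substitute $\mu$ for $\gamma(\theta)$ in the
resulting inequalities. The monomials $w_1,\dots,w_{b-2},\mu$ are
multiplicatively independent, so the exponent vectors remain nonzero.
\end{proof}

\section{Small polynomials on $\REe$-definable sets}\label{sec:exp}

We now prove the main geometric result.

\begin{Thm}\label{thm:small}
Let $X\subset[-1,1]^k$ have empty interior and a presentation of format $F$
and degree $D$. For every $\Lambda\ge1$, the set $X$ is $(d,\Lambda)$-small
for some $d=\poly(D,\Lambda)$.
\end{Thm}
\begin{proof}
We use induction on the number $b$ of unrestricted exponentials, which we
may take to be the same in all pieces. The case $b=0$ is
Corollary~\ref{cor:RE-small}. Let $b\ge1$.

\emph{Step 1: separating the exponentials.} By Lemma~\ref{lem:strata}, $X$
is the union of the projections of $\poly(D)$ strata $Y\subset\Reg G$ of
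dimension less than $k$. Let $\widetilde G$ be obtained from $G$ by
replacing each $e^{z_i}$ with a new variable $w_i>0$. At a point of $Y$,
with $w=e^z$, the differentials of $\widetilde G$ are independent because
their restrictions to the graph $w=e^z$ are. Thus $Y$ lifts to
$\Reg\widetilde G$, which has dimension less than $k+b$.

Let $V_Y\subset[-1,1]^k\times\R_+^b$ be the part over the cube of the
projection of $\Reg\widetilde G$ to $(x,w)$. It is $\RE$-definable of
degree $\poly(D)$. Let $X_0$ be the set of $x$ over which some $V_Y$ has a
fiber with interior. By the dimension bound, $X_0$ has empty interior.

Apply Lemma~\ref{lem:monomial} to each $V_Y$ over the complement of $X_0$.
We obtain $\poly(D)$ pairs $(\ell,\beta)$ such that every point of every
$Y$ with $x\notin X_0$ satisfies
\begin{equation}\label{eq:relation}
 |\ell\cdot z-\log\beta(x)|\le\poly(D)
\end{equation}
for one of these pairs.

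\emph{Step 2: choosing the precision.} For $M\ge1$ apply
Lemma~\ref{lem:values} to each $\beta$, and put
$X_*=X_0\cup\bigcup_\beta X_\beta$. This set has empty interior, and its
degree is $\poly(D)$ for every $M$. By Corollary~\ref{cor:RE-small} there
is $d_1=\poly(D,\Lambda)$, independent of $M$, such that $X_*$ is
$(d_1,2\Lambda+2)$-small.

Now take $M=(2\Lambda+4)d_1$. Let $X_1$ be the set of points of the cube
within distance $e^{-M}$ of $X_*$. By Lemma~\ref{lem:rules}(2), it is
$(d_1,2\Lambda+1)$-small.

\emph{Step 3: removing one exponential.} By \eqref{eq:relation} and
Lemma~\ref{lem:values}, there is an integer $L=\poly(D,\Lambda)$ such that
every point of $Y$ with $x\notin X_1$ satisfies
\begin{equation}\label{eq:slab}
 |\ell\cdot z-a|\le L
\end{equation}
for one of the pairs $(\ell,\beta)$ and some $a\in\Sigma_\beta$. There are
$\poly(D)$ choices of $(Y,\ell,a)$. Fix one. Reordering the variables, and
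changing the signs of $\ell$ and $a$ if necessary, assume $\ell_b>0$.
Substitute
\[
 z_i=\ell_bz_i'\quad(i<b),\qquad
 z_b=a/\ell_b+Lu'-\sum_{i<b}\ell_iz_i',
\]
with $z'\in\R^{b-1}$ and $u'\in I$. Since $\ell\cdot z-a=\ell_bLu'$, this
reaches every point satisfying \eqref{eq:slab}. Moreover
\[
 e^{z_i}=(e^{z_i'})^{\ell_b},\qquad
 e^{z_b}=e^{a/\ell_b}(e^{u'})^L\prod_{i<b}(e^{z_i'})^{-\ell_i}.
\]
After clearing positive denominators, the conditions defining $Y$ become
conditions of degree $\poly(D,\Lambda)$ with $b-1$ unrestricted
exponentials.

The union of the projections of these new sets is a set $X_2$ with
$X\setminus X_1\subset X_2\subset X$. By induction it is
$(d_2,2\Lambda+1)$-small for some $d_2=\poly(D,\Lambda)$.
Lemma~\ref{lem:rules}(1) completes the proof.
\end{proof}

\section{Exploring Galois orbits}\label{sec:count}

\subsection{The inductive step}\label{sec:step}

We first reduce to conjugates in the unit polydisc. Let
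$x\in A^\trans[\rho,H]$. There is a set of indices $J$ such that a
proportion at least $2^{-n}\rho$ of the conjugates $y$ of $x$ lie in
$A^\trans$ and satisfy $|y_i|>1$ exactly for $i\in J$. Invert the
coordinates indexed by $J$, on the open set where they are nonzero. This
map is injective, commutes with the Galois action and preserves heights. It
preserves the hypotheses on $A$, with bounded format and degree $O(D)$, and
it maps $A^\trans$ into the transcendental part of the image.

It therefore suffices to count the set $S$ of all $x\in\bar\Q^n$ of height
at most $H$ that have a proportion at least $2^{-n}\rho$ of their
conjugates in $B:=A^\trans\cap\D(1)$. Put
\[
 \Lambda=2^{n+1}\rho^{-1}(1+n\log H).
\]

Let $W\subset\C^n$ be a variety defined and irreducible over $\Q$, of
dimension $k\ge1$. It is cut out by $n+1$ polynomials of degree at most
$\deg W$. Its singular locus lies in a hypersurface of degree at most
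$\deg W$ not containing $W$. These polynomials come from generic
projections \cite[\S6.2]{BN}, so they can be chosen over $\Q$. Choose a
coordinate projection $f:\C^n\to\C^k$ that is dominant on $W$. Write
$W_{\rm reg}$ for the smooth locus.

\begin{Lem}\label{lem:step}
If $f(B\cap W_{\rm reg})$ is $(d,\Lambda)$-small, then $S\cap W$ lies in a
variety over $\Q$ of pure dimension $k-1$ and degree at most
$(d+\deg W)\deg W$.
\end{Lem}
\begin{proof}
If $x\in S\cap W_{\rm reg}$, then all its conjugates lie in $W_{\rm reg}$.
Lemma~\ref{lem:vanish} gives $P(f(x))=0$, and $P\circ f$ does not vanish
identically on $W$. Intersect $W$ with the union of $\{P\circ f=0\}$ and
the hypersurface containing the singular locus, and apply B\'ezout's
theorem.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:strata} to $A\cap W\cap[-1,1]^n$. The resulting strata
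have dimension at most $k$. Suppose that a point $x\in W_{\rm reg}$ lies in
the image of a stratum of dimension $k$. Near $x$, the real locus of $W$ is
a semialgebraic manifold of dimension $k$. The image of the stratum
contains a neighborhood of $x$ in this manifold, so $x\in A^\alg$.

Thus $B\cap W_{\rm reg}$ is covered by the images of the strata of
dimension less than $k$. Their image under $f$ has empty interior and a
presentation of degree $\poly(D,\deg W)$. By Theorem~\ref{thm:small},
Lemma~\ref{lem:step} applies with $d=\poly(D,\deg W,\Lambda)$.

Start from $W=\C^n$ and apply the lemma to every $\Q$-irreducible component
at each stage. After $n$ stages, $S$ is contained in a finite set of size
$\poly(D,\Lambda)$.
\end{proof}

For the second theorem we choose analytic models of $A$ once, before any
variety is introduced. In the rest of this section $O(\cdot)$ may depend on
$F$ and $D$.

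\begin{Lem}\label{lem:models}
Let $A$ be as in Theorem~\ref{thm:restricted}. There are a linear map
$\pi:\C^N\to\C^n$, depending only on $n$ and $F$, and $O(1)$ analytic sets
$Z\subset\C^N$, defined by elementary polynomials of degree $O(1)$, with
the following property. Let $W$ be any variety as above. Every
$x\in B\cap W_{\rm reg}$ equals $\pi(p)$ for a point $p\in Z\cap\D(3)$ of
one of these sets at which $Z\cap\pi^{-1}(W)$ has dimension less than $k$.
\end{Lem}
\begin{proof}
Apply Lemma~\ref{lem:strata} to $A$. Cover the range of each quantified
variable $v_i$ by the charts $v_i\in I$ and $1/v_i\in I$. We obtain $O(1)$
real strata $Y\subset\Reg G\cap I^N$ whose projections lie in $A$ and cover
$A\cap\D(1)$. Let $\pi$ be the complex linear extension of the projection.
In the complex case it is $u\mapsto(u_1+iu_2,\dots,u_{2n-1}+iu_{2n})$.
Write $x=\pi(y)$ with $y\in Y$.

Suppose first that $A\subset\R^n$. Take $Z=\{G=0\}$ and $p=y$. The map
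$\pi$ embeds the germ $(Z,y)$, and the real points of its image come from
$Y$. If $Z\cap\pi^{-1}(W)$ had dimension $k$ at $y$, the image would
contain the smooth germ $(W,x)$. Then $A$ would contain the real points of
this germ, contrary to $x\in A^\trans$.

Now suppose that $A$ is complex analytic, and let $\Reg G$ denote the
complex regular zero set. Let $T$ be an irreducible component through $y$
of the fiber $\{G=0,\ \pi=x\}$ in the open unit ball about $y$, and put
$j=\dim T$. Let $T^\circ\subset T$ consist of the points of $\Reg G$ at
which the fiber is smooth. It is connected and dense in $T$. It is also a
connected component of a definable set of degree $O(1)$, and hence has
degree $O(1)$.

By Lelong's inequality the volume of $T^\circ$ is bounded below. By
Wirtinger's formula and the uniform bound on finite fibers, there is a
projection $\lambda$ to $j$ of the coordinates such that
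\[
 \lambda\bigl(\{p\in T^\circ:\lambda|_{T^\circ}
 \text{ is a local isomorphism at }p\}\bigr)
\]
has measure bounded below. This set has degree $O(1)$, so by Vitushkin's
bound \cite[\S4]{BN} its boundary meets $O(\varepsilon^{1-2j})$ cubes of a
grid of mesh $\varepsilon$. It therefore contains a point $c$ of a fixed
finite grid. Take a corresponding $p\in T^\circ$ and put
$Z=\{G=0,\ \lambda=c\}$. If $j=0$, simply take $p=y$ and $Z=\{G=0\}$. There
are $O(1)$ possibilities for $Z$, and $p$ is isolated in
$Z\cap\pi^{-1}(x)$.

Let $h$ be a local equation of $A$ at $x$. Then $h\circ\pi$ is holomorphic
on a connected neighborhood of $T^\circ\cup\{y\}$ in $\Reg G$. It vanishes
on $Y$ near $y$, and hence identically. So $\pi$ induces a finite map of
germs $(Z,p)\to(A,x)$. If $Z\cap\pi^{-1}(W)$ had dimension at least $k$ at
$p$, its image would be the whole germ $(W,x)$. This again contradicts
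$x\in A^\trans$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:restricted}]
Let $Z'$ be the union of the components of dimension less than $k$ of the
sets $Z\cap\pi^{-1}(W)$ from Lemma~\ref{lem:models}. Then
$B\cap W_{\rm reg}\subset\pi(Z'\cap\D(3))$. By Lemma~\ref{lem:volume},
Proposition~\ref{prop:analytic} applies to $Z'$ and $f\circ\pi$ with
$\nu=O((\deg W)^{2n})$. So Lemma~\ref{lem:step} replaces $W$ by a variety of
degree $O((\deg W)^{2n+1}\Lambda^n)$.

Starting from $\C^n$, after $n$ stages we reach a finite set of size
$O(\Lambda^{\kappa'})$, where
\[
 \kappa'=n\sum_{i=0}^{n-1}(2n+1)^i\le(2n+1)^n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbits}]
Let $S$ now be the set in the corollary. The orbits in $S$ having a
proportion less than $\rho$ in $A^\trans$ contribute at most $\rho\#S$
points. Hence
\[
 \#(S\cap A^\trans)\le\rho\,\#S+N(D\rho^{-1}\log H)^\kappa .
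\]
Choose $\rho$ with $\rho^{\kappa+1}\#S=(D\log H)^\kappa$. If this gives
$\rho>1$, the trivial bound $\#S\le\rho\#S$ suffices.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

\subsection{Sharpness}

Some condition such as the one involving $\rho$ is necessary. The
transcendental arc $y=x^{\log3/\log2}$, $1\le x\le2$, contains the
infinitely many points $(2^r,3^r)$ with $r\in\Q\cap[0,1]$, all of height at
most $3$.

The next example shows that the power of $\#S$ in
Corollary~\ref{cor:orbits} cannot be made small. It adapts the classical
construction of convex curves with many lattice points, compare
\cite{Jar}.

\begin{Prop}\label{prop:sharp}
For each $m\ge1$ there are $c>0$ and arbitrarily large Galois orbits
$S\subset\bar\Q^{m+1}$ of height at most $2$ with the following property.
For some $m$-dimensional set $A\subset\R^{m+1}$, having a restricted
presentation of format and degree bounded in terms of $m$,
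\[
 \#(S\cap A^\trans)\ge c\,(\#S)^{m/(m+2)} .
\]
\end{Prop}
\begin{proof}
Let $p$ be a large prime, and let $S$ be the orbit of
\[
 \bigl(\cos(2\pi/p),\dots,\cos(2\pi/p^m),\ \cos(2\pi/p^{m+2})\bigr).
\]
Then $\#S\asymp p^{m+2}$. For $a=(a_0,\dots,a_m)\in\R^{m+1}$ put
\[
 y_i=p^{-i}\sum_{j<i}a_jp^j\quad(1\le i\le m),\qquad
 y_{m+1}=p^{-m-2}\sum_{j\le m}a_jp^j .
\]
This is an invertible linear map. Let $Q$ be the image of the paraboloid
$a_m=a_0^2+\dots+a_{m-1}^2$, and let
\[
 A=\{(\cos2\pi y_1,\dots,\cos2\pi y_{m+1}):y\in Q\cap(0,\tfrac12)^{m+1}\}.
\]
Take integers $1\le a_0,\dots,a_{m-1}\le p/(4m)$. They determine a point of
$A$. This point is the conjugate obtained by multiplying all the angles by
$\sum_{j\le m}a_jp^j$, which is prime to $p$. Distinct choices give
distinct points, so $\#(S\cap A)\ge\lfloor p/(4m)\rfloor^m$.

It remains to see that $A^\alg=\emptyset$. Suppose $A$ contains a
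semialgebraic arc, which we may take to be analytic. Along it the functions
$e^{2\pi iy_j}$ generate a field of transcendence degree one over $\C$. Let
$L$ be the smallest translate of a rational linear subspace that contains
the corresponding arc in $Q$. By Ax's theorem \cite{Ax}, the functions
$y_j$ and $e^{2\pi iy_j}$ together have transcendence degree at least
$\dim L+1$. So the arc is Zariski dense in $L$, and $L\subset Q$. This is
impossible, since $Q$ contains no real line.
\end{proof}

\subsection{Remaining questions}

The best value of $\delta$ is not determined here. For $\RE$-definable
subsets of $\R^n$ with $n\ge2$, our results place it between
$1/((2n+1)^n+1)$ and $2/(n+1)$.

With unrestricted exponentials we have proved neither the complex analytic
case nor that $\delta$ is independent of the format. The proof also does
not cover all the restricted Pfaffian functions of \cite{BNZ}, because
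Lemmas~\ref{lem:volume} and~\ref{lem:one} need the complex extensions of
the functions to be Pfaffian as well.

\end{document}
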